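\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\calA{{\mathcal A}}
\def\calI{{\mathcal I}}
\def\calJ{{\mathcal J}}
\def\calK{{\mathcal K}}
\def\calP{{\mathcal P}}
\def\calF{{\mathcal F}}
\def\frakU{{\mathfrak U}}
\def\fraka{{\mathfrak a}}
\def\bbQ{{\mathbb Q}}
\def\proj{\operatorname{proj}}

\begin{document}

\title{Homomorphic Expansions for Virtual Knotted Trivalent Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical knotted trivalent graphs have homomorphic expansions \cite{BD}, and so do their ``w-knotted'' relatives \cite{WKO2}. For virtual knots, which lie between the two, even the existence of a universal finite type invariant has been a conjecture, due to Polyak \cite{Po1, BHLR}.

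We construct a homomorphic expansion for virtual knotted trivalent graphs, and in particular for virtual knots, links and tangles, framed or not. This proves Polyak's conjecture: every rational weight system on arrow diagrams comes from a finite type invariant. We then prove that finite type invariants separate virtual braids and long flat virtual knots. It follows that our expansion is a complete invariant of long flat virtual knots, that the pure virtual braid groups are residually torsion-free nilpotent, and that the virtual braid groups are residually finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{BD}, Bar-Natan and Dancso propose to study a class of knotted objects by equipping it with operations, filtering it by the powers of its augmentation ideal, and looking for a \emph{homomorphic expansion}: a universal finite type invariant which respects the operations. They carry this out for classical knotted trivalent graphs, where the answer comes from Drinfel'd associators. In \cite{WKO1, WKO2} they do the same for w-knotted objects, where it comes from the Kashiwara--Vergne problem. Between these two theories lie Kauffman's virtual knots \cite{Ka}. Bar-Natan and Dancso expect this middle theory to be governed by the Etingof--Kazhdan quantization of Lie bialgebras \cite{WKO1}, but leave it open.

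In fact, the virtual analogue of Kontsevich's theorem has itself been missing. Finite type invariants of virtual knots were defined by Goussarov, Polyak and Viro \cite{GPV}. Their top derivatives are weight systems on arrow diagrams, and Polyak \cite{Po1} conjectured that every weight system occurs. The conjecture and its variants were checked by computer up to degree five in \cite{BHLR}. For pure virtual braids the analogous statement is a theorem of Lee \cite{Lee}, though on four or more strands there is no multiplicative expansion with values in horizontal diagrams \cite{BEER}.

It is understood that the work of Etingof and Kazhdan \cite{EK1, EK2} takes care of the braid-like Reidemeister moves (see also \cite{Ha}). The difficulty lies in the second move with oppositely oriented strands, and in the first move. A quantum group usually passes these only after corrections at cups and caps, and a virtual knot has no rotation numbers with which to place such corrections.

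Our main goal is to remove this difficulty. We show in Lemma~\ref{lem:u} that the value of a kink is \emph{exactly} the exponential of an isolated arrow. The relations forced on arrow diagrams by the troublesome moves then suffice, in all degrees, to make the corrections disappear. The outcome is a homomorphic expansion of virtual knotted trivalent graphs (Theorem~\ref{thm:main}), and with it Polyak's conjecture (Corollary~\ref{cor:polyak}).

Finally, we ask how strong these invariants are. We prove that they separate virtual braids and long flat virtual knots (Theorem~\ref{thm:sep} and its corollaries). The proof combines the ``over then under'' normal form of Chterental \cite{Ch} and of Bar-Natan, Dancso and van der Veen \cite{BDV} with an argument in the style of Magnus. For classical pure braids the corresponding fact goes back to Kohno \cite{Ko}. Residual torsion-free nilpotence of the pure virtual braid group was proven for three strands in \cite{BMVW} and, to our knowledge, was open for four or more. We do not decide whether finite type invariants separate classical knots, or arbitrary virtual knots.

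\section{Preliminaries}

This section fixes the objects and their associated graded spaces, and states the results on quantization that we import. Coefficients are rational, except in Section~\ref{sec:sep}, and graded spaces are completed.

\subsection{Virtual KTGs}

A \emph{skeleton} $\Gamma$ is a finite oriented graph, possibly with circle components, whose vertices are labeled univalent ends or trivalent vertices. A trivalent vertex is either a \emph{merge}, with two incoming \emph{branches} and an outgoing \emph{stem}, or a \emph{split}, with an incoming stem and two outgoing branches. The branches are numbered $1$ (left) and $2$ (right). The skeleton made of $n$ intervals is denoted $\uparrow_n$.

A \emph{Gauss diagram} on $\Gamma$ is a finite set of signed arrows with distinct endpoints inside the edges. An arrow stands for a crossing, with its tail on the over strand and its head on the under strand. We write $\sigma_{ij}$ for a positive arrow from an interval $i$ to an interval $j$, and $\sigma_{ij}^{-1}$ for a negative one.

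Products along a strand are read like compositions of operators, so the rightmost factor is met first. On two intervals we also need the product that reverses the order on the second interval only:
\[
 (x\otimes y)*(x'\otimes y')=xx'\otimes y'y.
\]

A \emph{virtual knotted trivalent graph} (vKTG) is a Gauss diagram modulo the following moves, performed on disjoint intervals anywhere in the skeleton. Here $\sigma=\sigma_{12}$.
\begin{itemize}
\item[$R2$:] $\sigma\sigma^{-1}=\sigma^{-1}\sigma=1$ and $\sigma*\sigma^{-1}=\sigma^{-1}*\sigma=1$.
\item[$R3$:] $\sigma_{12}\sigma_{13}\sigma_{23}=\sigma_{23}\sigma_{13}\sigma_{12}$.
\item[$R4$:] An arrow end on a stem, next to the vertex, may be traded for two ends on the branches. Doubling the tail of $\sigma$ gives $\sigma_{13}\sigma_{23}$, and doubling its head gives $\sigma_{13}\sigma_{12}$. For $\sigma^{-1}$ one takes the inverse words.
\end{itemize}
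The other oriented third moves follow from these \cite{Po2}. A \emph{kink} is an arrow whose two ends are adjacent. We allow any selection of the following \emph{optional moves}.
\begin{itemize}
\item[$R1'$:] A kink may be reversed, keeping its sign.
\item[$R1$:] A kink may be erased.
\item[$F$:] $\sigma_{12}=\sigma_{21}^{-1}$. This is a crossing change, and the resulting objects are called \emph{flat}.
\end{itemize}
With $R1$ and with $\Gamma$ a circle or an interval, we get the usual round or long virtual knots. Let $\calK(\Gamma)$ be the vector space spanned by vKTGs on $\Gamma$.

The operations are as follows. One may take \emph{disjoint unions}, and \emph{stitch} an outgoing end to an incoming end. One may \emph{delete} an edge which is not a stem, along with all arrows touching it. One may \emph{switch the orientation} of a component without trivalent vertices, changing the sign of each arrow that has exactly one end on it. Finally, one may \emph{unzip} an edge which begins as the stem of a merge and ends as the stem of a split. This replaces it by two edges and doubles its arrow ends as in $R4$. Unzip depends on the framing, so it is omitted when $R1$ is imposed.

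\subsection{Expansions and arrow diagrams}

For a Gauss diagram $D$ and a set $X$ of its arrows, put
\[
 [D,X]=\sum_{Y\subset X}(-1)^{|Y|}(D\setminus Y).
\]
The arrows in $X$ are then called \emph{semi-virtual}. We write $\langle D\rangle$ when all arrows are semi-virtual. Let $\calI^m$ be spanned by the $[D,X]$ with $|X|\ge m$. A \emph{finite type invariant} of degree at most $m$ is a functional that vanishes on $\calI^{m+1}$ \cite{GPV}. This fits the general setting of \cite{BD}:

\begin{proposition}\label{prop:filt}
$\calI^m$ is the $m$-th power of the augmentation ideal of the algebraic structure of vKTGs.
\end{proposition}

The proof is in the appendix. Set $\proj\calK=\prod_m\calI^m/\calI^{m+1}$. An \emph{expansion} is a filtered map $Z:\calK\to\proj\calK$ whose associated graded map is the identity. It is \emph{homomorphic} if it commutes with all the operations.

An \emph{arrow diagram} is a Gauss diagram without signs, graded by its number of arrows. Write $r_{ij}$ for an unsigned arrow and $r=r_{12}$. The two kinds of kink are $C$ (tail met first) and $C'$ (head met first). Put $t=t_{12}=r_{12}+r_{21}$. Let $\calA(\Gamma)$ be the span of arrow diagrams modulo the local relations
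\begin{itemize}
\item[$6T$:] $[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0$;
\item[$XII$:] $r\cdot r=r*r$;
\item[$VI$:] an arrow end on a stem, next to the vertex, equals the sum of the corresponding ends on the two branches.
\end{itemize}
When $R1'$, $R1$ or $F$ is imposed, we add the relation $C=C'$, $C=C'=0$ or $t=0$, respectively.

Making all arrows positive and semi-virtual defines a map
\[
 \pi:\calA(\Gamma)\longrightarrow\proj\calK(\Gamma).
\]
Indeed, $6T$, $VI$ and the optional relations are the lowest order parts of $R3$, $R4$ and the optional moves. Either form of $R2$ gives $\sigma^{-1}-1\equiv-(\sigma-1)$ modulo $\calI^2$, and subtracting the two forms gives $XII$. The map $\pi$ is onto, because $\sigma^{\pm1}=1+(\sigma^{\pm1}-1)$. Polyak's conjecture says that $\pi$ is injective for knots.

On arrow diagrams the operations become the following familiar maps. Unzip is the map $\Delta$ which sums over all lifts of the arrow ends to two copies of a strand. Deletion is the map $d$ which kills diagrams with an end on the strand. Orientation switch is the map $S$ which reverses the strand and gives a sign $-1$ to each end on it. These maps and the stitching map $m$ obey the axioms of a cocommutative Hopf algebra, whichever strands they are applied to. We may therefore compute in $\calA(\uparrow_n)$ as in an $n$-th tensor power, and write for instance $r=\sum a_i\otimes b_i$ and $C=\sum b_ia_i$.

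\subsection{Acyclic diagrams and quantization}\label{sec:EK}

A \emph{cascade} in a diagram is a path which runs forward along the strands and may jump from the tail of an arrow to its head. A diagram is \emph{acyclic} if it has no closed cascade. It is \emph{OU} (over then under) if on every strand all tails come before all heads.

Consider the linear symmetric monoidal category freely generated by a Lie bialgebra $\fraka$ and Drinfel'd--Yetter modules $V_1,\dots,V_n$. Each module has an action $\fraka\otimes V_i\to V_i$ and a compatible coaction $V_i\to\fraka\otimes V_i$. Let $\frakU_n$ be the endomorphism algebra of $V_1\otimes\dots\otimes V_n$, graded by the total number of coactions and cobrackets.

Draw the $V_i$ as strands, coactions as tails and actions as heads. Elements of $\frakU_n$ are then acyclic diagrams on $\uparrow_n$, which may have internal bracket and cobracket vertices. Evaluating an element on a tensor product of two modules is the operation $\Delta$. The module axioms are the directed $STU$ relations, and they imply every $6T$ relation whose six terms are acyclic. We use three published results.

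\begin{theorem}[\cite{En}; see also \cite{AT2}]\label{thm:basis}
The OU arrow diagrams form a basis of $\frakU_n$.
\end{theorem}

\begin{theorem}[\cite{Po1}]\label{thm:stu}
The space of arrow diagrams modulo $6T$ does not change if one allows bracket and cobracket vertices, with no oriented cycle made of internal edges, and imposes the directed $STU$, $AS$ and $IHX$ relations.
\end{theorem}

Thus there are maps $\frakU_n\to\calA(\uparrow_n)$ which respect $\Delta$ and $d$ and turn composition into stitching.

Recall that a Yetter--Drinfel'd module over a Hopf algebra $H$ with antipode $s$ is a left module with a left coaction $v\mapsto v_{-1}\otimes v_0$, such that
\[
 (hv)_{-1}\otimes(hv)_0=h_1v_{-1}s(h_3)\otimes h_2v_0.
\]
The braiding of such modules is the flip composed with
\[
 R(v\otimes w)=v_0\otimes v_{-1}w.
\]
Fix a Drinfel'd associator $\Phi$ with rational coefficients.

\begin{theorem}[\cite{EK1, EK2, EK6}; for the universal form see \cite{AT1, Se}]\label{thm:EK}
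There is a Hopf algebra $H$ with invertible antipode, and a braided tensor functor from Drinfel'd--Yetter $\fraka$-modules, with associativity $\Phi(t_{12},t_{23})$ and braiding given by $e^{t/2}$, to Yetter--Drinfel'd $H$-modules. The functor keeps the underlying objects. All the structure maps are given by universal formulas, that is, by morphisms in the completed Karoubi envelope of the category above. The tensor structure is an element $J=1+\cdots$ of $\frakU_2$ with $d_1J=d_2J=1$, and $R=1+r+\cdots$.
\end{theorem}

Here $J$ is an isomorphism from the tensor product of the two $H$-modules to the $H$-module of the tensor product. Put $\Delta_J(x)=J^{-1}\Delta(x)J$. The theorem gives
\begin{gather}
 R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12},\qquad d_1R=d_2R=1,\label{eq:ybe}\\
 (\Delta_J\otimes1)R=R_{13}R_{23},\qquad(1\otimes\Delta_J)R=R_{13}R_{12},\label{eq:hex}\\
 R_{21}R=J^{-1}e^tJ.\label{eq:twist}
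\end{gather}

\section{The homomorphic expansion}

\begin{theorem}\label{thm:main}
For every skeleton and every selection of optional moves, the map $\pi:\calA(\Gamma)\to\proj\calK(\Gamma)$ is an isomorphism. The algebraic structure of vKTGs has a homomorphic expansion $Z$.
\end{theorem}

\begin{corollary}[Polyak's conjecture]\label{cor:polyak}
For long or round virtual knots, and for virtual links and tangles, every functional on the degree $m$ part of $\calA$ is the weight system of a rational finite type invariant of degree at most $m$.
\end{corollary}

The invariant is the functional composed with $Z$. In the unframed case $XII$ is redundant by Lemma~\ref{lem:C} below, so the only relations are $6T$ and $C=C'=0$, as Polyak predicted.

We will send a crossing to $R$ and a vertex to $J^{\pm1}$, after one change of gauge. The work is in checking the second form of $R2$, the kinks, and the orientation switch.

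\subsection{The value of a kink}

We write $C_i$ for $C$ placed on strand $i$.

\begin{lemma}\label{lem:C}
The $6T$ relation implies
\begin{equation}\label{eq:C}
 [C_1,r]=r\cdot r-r*r=-[C_2,r].
\end{equation}
Consequently $C_1+C_2$ is central in $\frakU_2$, and in $\calA$ the kink $C$ commutes with every arrow end.
\end{lemma}

\begin{proof}
The $6T$ relation reads
\[
 \sum[a_i,a_j]\otimes b_i\otimes b_j+\sum a_i\otimes[b_i,a_j]\otimes b_j+\sum a_i\otimes a_j\otimes[b_i,b_j]=0.
\]
Apply $x\otimes y\otimes z\mapsto yx\otimes z$. The first two sums give $[C_1,r]$ and the last gives $r*r-r\cdot r$. Next apply $x\otimes y\otimes z\mapsto x\otimes zy$. The first sum gives $r*r-r\cdot r$ and the other two give $-[C_2,r]$. This proves \eqref{eq:C}, and the claim about $\calA$ follows from $XII$.

The commutator of $C_1+C_2$ with an OU diagram is a sum over its arrows, each contributing one term for its tail and one for its head. These two terms cancel by \eqref{eq:C}. Every diagram in this calculation arises from an OU diagram by doubling an arrow or by adding a short forward arrow. All of them are acyclic, so the calculation is valid in $\frakU_2$. Now use Theorem~\ref{thm:basis}.
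\end{proof}

Define the Drinfel'd element $u\in\frakU_1$ by $u(v)=s(v_{-1})v_0$. As with every Yetter--Drinfel'd module,
\begin{equation}\label{eq:drinfeld}
 u(hv)=s^2(h)u(v),\qquad u_{V\otimes W}=(R_{21}R)^{-1}(u\otimes u).
\end{equation}
These identities are due to Drinfel'd \cite{Dr}. We verify them in the appendix.

\begin{lemma}\label{lem:u}
In $\frakU_1$ we have $u=e^{-C}$.
\end{lemma}

\begin{proof}
The second identity in \eqref{eq:drinfeld} says that $\Delta_J(u)=(R_{21}R)^{-1}(u\otimes u)$. By \eqref{eq:twist}, $x=u$ solves
\begin{equation}\label{eq:x}
 \Delta(x)=e^{-t}\,J\,(x\otimes x)\,J^{-1}.
\end{equation}
We have $\Delta(C)=C_1+C_2+t$, and $C_1+C_2$ commutes with $t$ and $J$ by Lemma~\ref{lem:C}. So $x=e^{-C}$ solves \eqref{eq:x} too.

Both solutions have constant term $1$. If they differ, the lowest degree part $z$ of their difference has positive degree and satisfies
\[
 \Delta(z)=z\otimes1+1\otimes z.
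\]
Write $z$ in the OU basis. In $\Delta(z)$, which is then also written in the OU basis, keep only the diagrams with all tails on strand $1$ and all heads on strand $2$. Each basis diagram of $z$ has exactly one such lift, and is recovered from it by stitching. The right hand side contains no such diagram. Hence $z=0$.
\end{proof}

\begin{remark}
Lemma~\ref{lem:u} says in particular that $s^2$ acts as the exponential of the canonical derivation (cobracket followed by bracket) of $\fraka$. This has long been expected, and is closely related to \v{S}evera's description of the antipode as a half twist \cite{Se}. What we need is the identity for $u$ itself, on the level of diagrams. Acyclicity is essential in its proof: $\calA(\uparrow_1)$ does have primitive elements of positive degree, such as $C-C'$ when no optional move is imposed.
\end{remark}

From now on we work in $\calA$. Let $\kappa(x\otimes y)=yx$ denote the stitching that puts strand $1$ before strand $2$.

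\begin{lemma}\label{lem:R2}
In $\calA$ we have $R*R^{-1}=R^{-1}*R=1$ and $\kappa(R^{\pm1})=e^{\pm C}$.
\end{lemma}

\begin{proof}
Define $R^{(k)}\in\frakU_2$ by $R^{(k)}(v\otimes w)=v_0\otimes s^k(v_{-1})w$. Since $v_{-1}s^{-1}(v_{-2})\otimes v_0=1\otimes v$, we have $R^{-1}=R^{(-1)}$.

In a $*$-product the two elements of $H$ act on $w$ in the opposite order. So the identities
\[
 s(v_{-2})v_{-1}\otimes v_0=v_{-2}s(v_{-1})\otimes v_0=1\otimes v
\]
show that $R^{(1)}$ is the two-sided $*$-inverse of $R$. These are identities between acyclic diagrams, since in $R^{(k)}$ nothing leads from strand $2$ back to strand $1$.

By the first identity in \eqref{eq:drinfeld},
\[
 R^{(1)}=(1\otimes u)R^{(-1)}(1\otimes u)^{-1}.
\]
Lemmas~\ref{lem:C} and~\ref{lem:u} show that in $\calA$ the element $u=e^{-C}$ commutes with every arrow end. Thus $R^{(1)}=R^{-1}$ in $\calA$, which is the first claim.

It also follows that $\kappa(R^{-1})=\kappa(R^{(1)})=u=e^{-C}$. Finally, apply $\kappa$ to $R^{-1}*R=1$. The result is $\kappa(R)$ with $u$ inserted at the stitch. Moving $u$ out gives $u\,\kappa(R)=1$.
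\end{proof}

\subsection{The orientation switch}

For $w=1+\cdots$ in $\calA(\uparrow_1)$, consider the change of gauge
\begin{equation}\label{eq:gauge}
 R\mapsto(w\otimes w)R(w\otimes w)^{-1},\qquad J\mapsto\Delta(w)J(w\otimes w)^{-1}.
\end{equation}
It preserves \eqref{eq:ybe}, \eqref{eq:hex} and the identities $R=1+r+\cdots$ and $d_1J=d_2J=1$. It preserves \eqref{eq:twist}, because $t$ commutes with $\Delta(w)$ by $6T$. It preserves Lemma~\ref{lem:R2}, because $w$ commutes with $C$.

\begin{lemma}\label{lem:S}
After a change of gauge,
\[
 (S\otimes1)R^{\pm1}=(1\otimes S)R^{\pm1}=R^{\mp1}.
\]
\end{lemma}

\begin{proof}
Put $Q=m(S\otimes1)J$ and $\tilde S(x)=Q^{-1}S(x)Q$. Then $m(\tilde S\otimes1)Y=Q^{-1}m(S\otimes1)(JY)$ for any $Y$, and so
\[
 m(\tilde S\otimes1)\Delta_J(x)=Q^{-1}m(S\otimes1)\bigl(\Delta(x)J\bigr)=d(x).
\]
Applying this to the two equations \eqref{eq:hex} gives
\[
 (\tilde S\otimes1)(R)\cdot R=1,\qquad R*(1\otimes\tilde S)(R)=1.
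\]
By Lemma~\ref{lem:R2}, applying $\tilde S$ to either strand therefore turns $R$ into $R^{-1}$. Now apply $\tilde S$ to either strand of $R*R^{-1}=1$. Since $\tilde S$ reverses products, this turns the $*$-product into an ordinary product. We conclude that $\tilde S$ on either strand also turns $R^{-1}$ into $R$.

The map $\tilde S^2$ is conjugation by $y=Q^{-1}S(Q)$. So $y$ commutes with each of the two legs of $R$. As $R-1=r+\cdots$, induction on the degree expresses $r$ as a convergent combination of elements stitched together from copies of $R$. Hence $y$ commutes with every arrow end.

It follows that $S(y)=y^{-1}$, that $Q'=Qy^{1/2}$ is fixed by $S$, and that $\tilde S(x)=Q'^{-1}S(x)Q'$. Let $w=Q'^{1/2}$. Then $S(w)=w$ and
\[
 S(wxw^{-1})=w^{-1}S(x)w=w\tilde S(x)w^{-1}.
\]
So the change of gauge \eqref{eq:gauge} replaces $\tilde S$ by $S$.
\end{proof}

We fix this gauge for the rest of the paper.

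\subsection{Proof of Theorem~\ref{thm:main}}

Given a Gauss diagram, replace each $\sigma^{\pm1}$ by $R^{\pm1}$. Place $J$ on the two branches of each merge and $J^{-1}$ on the two branches of each split, next to the vertex. Call the result $Z\in\calA(\Gamma)$.

\emph{Invariance.} The first form of $R2$ is clear, and the second is Lemma~\ref{lem:R2}. The move $R3$ is \eqref{eq:ybe}.

For $R4$, let $x$ be a leg of $R^{\pm1}$ lying on a stem. Moving it to the branches by $VI$ gives
\[
 \Delta(x)J=J\Delta_J(x)\quad\text{at a merge},\qquad J^{-1}\Delta(x)=\Delta_J(x)J^{-1}\quad\text{at a split}.
\]
By \eqref{eq:hex}, $\Delta_J(x)$ is the value of the doubled arrow.

A kink whose tail comes first has the value $e^{\pm C}$, by Lemma~\ref{lem:R2}. By Lemma~\ref{lem:S} we have $(S\otimes S)R^{\pm1}=R^{\pm1}$, so a kink whose head comes first has the value $S(e^{\pm C})=e^{\pm C'}$. This gives invariance under $R1'$ modulo $C=C'$, and under $R1$ modulo $C=C'=0$. Modulo $t=0$, equation \eqref{eq:twist} becomes $R=R_{21}^{-1}$, which is invariance under $F$.

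\emph{Universality.} Since $R^{\pm1}-1=\pm r+\cdots$, the map $Z$ sends $\calI^m$ to degrees at least $m$. Since also $J=1+\cdots$, the composite $(\operatorname{gr}Z)\circ\pi$ is the identity of $\calA(\Gamma)$. As $\pi$ is onto, it is an isomorphism, and $Z$ is an expansion.

\emph{Homomorphicity.} Disjoint union and stitching commute with $Z$ by construction. Deletion does because $d_iR=d_iJ=1$, and orientation switch does by Lemma~\ref{lem:S}. If an edge to be unzipped carries a product $x$ of legs of $R^{\pm1}$, then unzipping it in $\calA$ produces $J^{-1}\Delta(x)J=\Delta_J(x)$. By \eqref{eq:hex}, this is the value of the unzipped diagram. \qed

\begin{remark}
No correction factors occur in the unzip formula. This does not conflict with the non-existence theorem of \cite{BD}, whose proof switches the orientation of an edge that ends at a vertex. That operation is not defined for merges and splits.
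\end{remark}

\section{The relationship with Drinfel'd associators}

In \cite{BD} an associator appears as the value of a tetrahedron. In the virtual theory it is a ratio of the values of two trees. Let $T_L$ and $T_R$ be the two arrow-free trees with three incoming ends and two merges, in which strands $1,2$, respectively strands $2,3$, merge first. Use $VI$ to push their values onto the three incoming edges, and so regard them as elements of $\calA(\uparrow_3)$.

\begin{proposition}
$Z(T_R)\,Z(T_L)^{-1}=\Phi(t_{12},t_{23})$.
\end{proposition}

\begin{proof}
We have $Z(T_L)=(\Delta\otimes1)(J)\,J_{12}$ and $Z(T_R)=(1\otimes\Delta)(J)\,J_{23}$. In the original gauge the claim is thus the statement, in Theorem~\ref{thm:EK}, that $J$ is a tensor structure. A change of gauge conjugates the ratio by $(\Delta\otimes1)\Delta(w)$, which commutes with $t_{12}$ and $t_{23}$.
\end{proof}

So the value of a crossing is the quantum $R$-matrix, the value of a vertex is the Etingof--Kazhdan twist, and the associator is the coboundary of the vertex. This is the picture anticipated in \cite{WKO1}.

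\section{A separation theorem for virtual braids and flat knots}\label{sec:sep}

In this section the coefficients lie in any nonzero commutative ring $k$. Let $\calP$ be the $k$-module spanned by the acyclic Gauss diagrams on $\uparrow_n$, modulo those oriented Reidemeister moves of all three types whose two sides are acyclic. Let $\calI^m\calP$ be spanned by the $[D,X]$ with $D$ acyclic and $|X|\ge m$.

\begin{theorem}\label{thm:sep}
$\bigcap_m\calI^m\calP=0$.
\end{theorem}

Call two arrows \emph{twins} if their tails are adjacent and their heads are adjacent. An OU diagram is \emph{reduced} if it has no kink and no twins of opposite signs. The pure virtual braid group $PvB_n$ is generated by the $\sigma_{ij}$, subject to $R3$ and to the commutation of generators with disjoint indices. Braid diagrams are acyclic. We use the following result of Bar-Natan, Dancso and van der Veen, whose second part is a form of a theorem of Chterental \cite{Ch}.

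\begin{theorem}[\cite{BDV}]\label{thm:OU}
Every acyclic diagram is equivalent, by Reidemeister moves through acyclic diagrams, to a unique reduced OU diagram. Distinct elements of $PvB_n$ have distinct reduced OU diagrams.
\end{theorem}

Thus $\calP$ is free on the reduced OU diagrams. Let $\calF^m\subset\calP$ be spanned by the $\langle D\rangle$ for which $D$ is OU and has at least $m$ arrows. We first show that passing to OU form does not lower the filtration.

\begin{lemma}\label{lem:glide}
$\calI^m\calP=\calF^m$.
\end{lemma}

\begin{proof}
We have $[D,X]=\sum\langle E\rangle$, summed over the subdiagrams $E$ of $D$ which contain $X$. So it is enough to show that $\langle D\rangle\in\calF^{|D|}$ for every acyclic $D$, where $|D|$ is the number of arrows. We use induction on
\[
 \xi(D)=\sum_c 3^{\text{number of jumps of }c},
\]
where $c$ runs over the finitely many cascades from the beginning of a strand to the end of a strand. Erasing arrows does not increase $\xi$.

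If $D$ is OU there is nothing to prove. Otherwise the head of some arrow $a$ is immediately followed by the tail of an arrow $b$, and $a\ne b$ by acyclicity. The \emph{glide move} of \cite{BDV}, which is an $R2$ move followed by an $R3$ move, turns $D$ into a diagram $D'$ as follows. It exchanges the head of $a$ with the tail of $b$. It also adds two arrows $a'$ and $a''$ of opposite signs, whose tails lie just on either side of the tail of $a$, and whose heads lie just on either side of the head of $b$.

Only one way of passing through this local picture is affected. The double jump along $a$ and $b$, of weight $9$, is replaced by the two single jumps along $a'$ and $a''$, of total weight $6$. Hence $D'$ is acyclic and $\xi(D')<\xi(D)$.

For $Y\subset\{a,b,a',a''\}$, let $D'_Y$ be $D'$ with those of the four arrows that are not in $Y$ erased. The glide move remains valid after erasing any of the other arrows. So we may make all other arrows semi-virtual and expand both sides of the move:
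\[
 \langle D\rangle+\langle D'_{\{a\}}\rangle+\langle D'_{\{b\}}\rangle+\langle D'_\emptyset\rangle=\sum_Y\langle D'_Y\rangle.
\]
Once $a$ and $b$ are erased, $a'$ and $a''$ cancel by $R2$. This gives
\[
 \langle D'_{\{a'\}}\rangle+\langle D'_{\{a''\}}\rangle+\langle D'_{\{a',a''\}}\rangle=0.
\]
Therefore $\langle D\rangle$ is the sum of the $\langle D'_Y\rangle$ with $|Y|\ge2$ and $Y\ne\{a',a''\}$. Each of these diagrams has at least $|D|$ arrows, and has smaller $\xi$ than $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We detect elements by counting subdiagrams, as in the Magnus expansion of a free group. Twins of equal sign obstruct such a count, so we first break them up by doubling.

Replace each strand $p$ by three lines $p_0,p_1,p_2$. Given an OU diagram $D$, form $\delta D$ by replacing each arrow from strand $p$ to strand $q$ with two arrows of the same sign. Their tails lie on $p_1$ and $p_2$, and their heads are consecutive on $q_0$. The heads come in the order $(1,2)$ if the sign is positive, and $(2,1)$ if it is negative. Ends coming from different arrows of $D$ keep their order. Note that $D$, including its signs, can be read off from the unsigned diagram underlying $\delta D$.

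Call an unsigned diagram $E$ on these lines \emph{tight} if it has no twins, and if for no $p$ the first head on $p_0$ belongs to an arrow whose tail is the last one on $p_1$ or on $p_2$. For tight $E$, let $\varphi_E(D)$ be the number of subdiagrams of $\delta D$ isomorphic to $E$, each counted with the product of its signs. We establish three facts.

\emph{(i) $\varphi_E$ is unchanged by erasing a kink, or twins of opposite signs, from an OU diagram.} A kink of $D$ joins the last tail on some strand $p$ to the first head on $p$. A subdiagram of $\delta D$ containing either of its two copies is not tight, and so is not counted.

Twins of opposite signs in $D$ give four arrows of $\delta D$ whose heads come in the order $(1,2,2,1)$ or $(2,1,1,2)$. The middle two are twins of opposite signs. A tight subdiagram cannot contain both, and the subdiagrams containing just one of them cancel in pairs. After the middle two are erased, the same applies to the outer two.

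By (i) and Theorem~\ref{thm:OU}, $\varphi_E$ defines a functional on $\calP$, and this functional can be computed on any OU diagram.

\emph{(ii) $\varphi_E$ vanishes on $\calF^m$ for $m>|E|$.} If $|D|>|E|$, each copy of $E$ in $\delta D$ misses both descendants of some arrow of $D$. Its contributions to the alternating sum $\langle D\rangle$ cancel.

\emph{(iii) If $D$ is reduced, the unsigned diagram $E$ underlying $\delta D$ is tight.} Suppose that two arrows of $\delta D$ have adjacent heads and have their tails on the same line. Then they come from two arrows of $D$ with adjacent heads and opposite signs. If their tails were adjacent as well, $D$ would not be reduced. Similarly, a failure of the second tightness condition would give a kink in $D$.

Now let $z\ne0$ be an element of $\calP$, written as a combination of reduced OU diagrams. Choose a diagram $D$ occurring in $z$ with the largest number of arrows, and let $E$ be as in (iii). Then $\varphi_E(D)=1$. For every other $D_1$ occurring in $z$, the diagram $\delta D_1$ has at most $|E|$ arrows, and its unsigned diagram is not $E$. So $\varphi_E(D_1)=0$, and hence $\varphi_E(z)\ne0$. By (ii) and Lemma~\ref{lem:glide}, $z\notin\calI^{|E|+1}\calP$.
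\end{proof}

\begin{corollary}\label{cor:braids}
For every $n$ and $k$, the powers of the augmentation ideal of $k[PvB_n]$ have zero intersection. Thus finite type invariants separate pure virtual braids. The group $PvB_n$ is residually torsion-free nilpotent, bi-orderable, and residually a finite $p$-group for every prime $p$. The virtual braid group $vB_n=PvB_n\rtimes S_n$ is residually finite.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:OU}, $k[PvB_n]$ embeds in $\calP$. The $m$-th power $I^m$ of its augmentation ideal is spanned by braid diagrams with $m$ semi-virtual crossings, so it maps into $\calI^m\calP$. Theorem~\ref{thm:sep} gives the first claim.

Hence the normal subgroups $PvB_n\cap(1+I^m)$ have trivial intersection. The quotient by each of them is a finitely generated group of unipotent elements in the finite-dimensional algebra $k[PvB_n]/I^m$, when $k$ is a field. It is torsion-free nilpotent for $k=\bbQ$, and a finite $p$-group for $k=\mathbb F_p$. Finally, residually torsion-free nilpotent groups are bi-orderable, and residual finiteness passes to finite extensions.
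\end{proof}

\begin{corollary}\label{cor:flat}
Impose the optional moves $R1$ and $F$. Then the expansion $Z:\calK(\uparrow_n)\to\calA(\uparrow_n)$ is injective. In particular, it is a complete invariant of long flat virtual knots, that is, of Turaev's open virtual strings \cite{Tu}.
\end{corollary}

\begin{proof}
Order the points of $\uparrow_n$ first by strand and then along the strand. Using $F$, every Gauss diagram has a unique \emph{descending} form, in which each arrow points forward in this order. Descending diagrams are acyclic.

A Reidemeister move between flat diagrams becomes a Reidemeister move between their descending forms, because the order assigns consistent heights to the intervals involved. So we obtain a map $\calK(\uparrow_n)\to\calP$. It is injective, since flattening is a left inverse. It commutes with erasing arrows, so it preserves the filtrations. By Theorem~\ref{thm:sep}, $\bigcap_m\calI^m=0$ in $\calK(\uparrow_n)$. The kernel of an expansion is exactly this intersection.
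\end{proof}

\begin{remark}
The invariants used in Theorem~\ref{thm:sep} are defined on acyclic tangles only, and we do not claim that they extend to all virtual tangles. The diagram of a nontrivial long classical knot always has a closed cascade, so the argument does not reach classical knots.
\end{remark}

\section{Appendix}

\noindent{\bf Proof of Proposition~\ref{prop:filt}.}
Let $\calJ$ be the augmentation ideal, spanned by the differences of vKTGs with the same skeleton. Its $m$-th power $\calJ^m$ is spanned by the outputs of compositions of operations with at least $m$ inputs from $\calJ$. Modulo $\calI^1$, every diagram is congruent to the arrow-free diagram on its skeleton. So $\calJ=\calI^1$.

Disjoint union adds the numbers of semi-virtual arrows. Stitching and orientation switch preserve this number. Deletion either preserves it or gives zero. Doubling an end of a semi-virtual arrow gives an expression of the form $xy-1=(x-1)y+(y-1)$, so unzip does not lower the number either. Hence $\calJ^m\subset\calI^m$.

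Conversely, every Gauss diagram is stitched together from single arrows on two intervals, single vertices and bare intervals. This presents $[D,X]$ as an expression with $|X|$ inputs of the form $\sigma^{\pm1}-1\in\calJ$. \qed

\bigskip

\noindent{\bf Proof of \eqref{eq:drinfeld}.}
The calculations below use only the Hopf and Yetter--Drinfel'd axioms, so they hold in any symmetric monoidal category. First,
\[
 u(hv)=s\bigl(h_1v_{-1}s(h_3)\bigr)h_2v_0=s^2(h_3)s(v_{-1})s(h_1)h_2v_0=s^2(h)u(v).
\]
Similarly, the coaction sends $u(v)$ to
\[
 s(v_{-2})v_{-1}s^2(v_{-4})\otimes s(v_{-3})v_0=s^2(v_{-1})\otimes u(v_0).
\]
Together these show that $u\otimes u$ commutes with the braiding $c(v\otimes w)=v_{-1}w\otimes v_0$. Since $c$ is $H$-linear,
\begin{align*}
 c_{V,W}\bigl(u_{V\otimes W}(v\otimes w)\bigr)
 &=s(v_{-2}w_{-1})\cdot(v_{-1}w_0\otimes v_0)\\
 &=s(v_{-2}w_{-1})v_{-1}w_0\otimes s(v_{-3}w_{-2})v_0\\
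 &=u(w_0)\otimes s(w_{-1})u(v)\\
 &=(u\otimes u)\bigl(w_0\otimes s^{-1}(w_{-1})v\bigr).
\end{align*}
The last expression is $(u\otimes u)\,c_{W,V}^{-1}(v\otimes w)$. Therefore
\[
 u_{V\otimes W}=(c_{W,V}c_{V,W})^{-1}(u\otimes u),
\]
and $c_{W,V}c_{V,W}=R_{21}R$. \qed

\end{document}
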